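\documentclass{llncs}
\usepackage{times}
\usepackage{amsfonts,amssymb,amsmath,algorithmic,algorithm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\rank}{{\rm rank}}
\newcommand{\ex}{{\rm ex}}
\newcommand{\load}{{\rm load}}

\title{Approximate Shortest Paths in Polynomial Time and Polylogarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
We ask how much work space a polynomial-time algorithm needs in order to report an approximately shortest path in a general undirected graph. The best previous bound, $n/2^{\Theta(\sqrt{\log n})}$, comes from exact algorithms. We give a deterministic polynomial-time algorithm with space $O(\log^6 n)$ and stretch $n^{O(1/\log\log n)}$. More generally, stretch $2^{O(k)}$ is obtained in space $n^{1/k}\log^{O(1)}n$, with a running time whose exponent does not depend on $k$. For any fixed $\epsilon,\delta>0$, we also obtain stretch $1+\epsilon$ in polynomial time and space $O(n^\delta)$.
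\end{abstract}

\section{Introduction}

\subsection{Connectivity in Small Space}
Suppose that an $n$-vertex graph is given in read-only memory, and we wish to know whether it has a path from $s$ to $t$. Breadth-first search answers this quickly, but uses linear work space. Savitch's algorithm \cite{Sav70} uses only $O(\log^2 n)$ space, but runs in time $n^{\Theta(\log n)}$. A basic question is whether one algorithm can be efficient in both respects.

For undirected graphs the answer is yes. Barnes and Ruzzo \cite{BR91} achieved polynomial time with space $O(n^\delta)$, for any fixed $\delta>0$. Nisan \cite{Nis94} achieved polynomial time with space $O(\log^2 n)$, and Reingold \cite{Rei08} reduced the space to $O(\log n)$. For directed graphs, the best polynomial-time algorithm is still that of Barnes, Buss, Ruzzo and Schieber \cite{BBRS98}, which uses space $n/2^{\Theta(\sqrt{\log n})}$.

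\subsection{Shortest Paths in Small Space}
Computing exact distances is NL-complete even in undirected graphs (see \cite{Tan07}). The state of the art for distances is therefore that of the directed problem. The algorithm of \cite{BBRS98} is a space-saving form of breadth-first search, and a sublinear bound for weighted distances was obtained only recently \cite{CDS26}.

This leads to approximation, whose study in small space was initiated by Tantau \cite{Tan07}. An algorithm has {\em stretch} $\alpha$ if it reports an $s$-$t$ path at most $\alpha$ times longer than a shortest one. In directed graphs any finite stretch decides reachability, so we consider undirected graphs. The connectivity algorithms above give no useful bound on the stretch. To our knowledge, it was open whether stretch $n^{o(1)}$ can be achieved in polynomial time and polylogarithmic space, or even in polynomial time and space $n^{0.99}$.

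\subsection{Our Results}
We answer both questions affirmatively, with two deterministic algorithms. They apply to undirected graphs with polynomially bounded weights.

The first is the analogue for distances of the Barnes--Ruzzo theorem. For fixed $\epsilon>0$ and $k$, it has stretch $1+\epsilon$, space $O(n^{1/k}\log n)$ and running time $n^{O(k^2/\epsilon)}$. See Theorem~\ref{thm:simple}. Stretch $1$ with such bounds for all $k$ would give a polynomial-time $O(n^\delta)$-space algorithm for directed reachability, for every $\delta>0$.

The second algorithm is our main result, and is the analogue of Nisan's theorem. It has stretch $2^{O(k)}$ and space $O(n^{1/k}\log^2 n+\log^6 n)$, and its running time is one fixed polynomial for all $k$. See Theorem~\ref{thm:main}. Taking $k=\lceil\log n/\log\log n\rceil$ gives stretch $n^{O(1/\log\log n)}$ in polynomial time and space $O(\log^6 n)$. We do not obtain constant stretch in polylogarithmic space.

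\subsection{Overview of Techniques}
Our approach resembles the path-reporting oracle of Elkin, Neiman and Wulff-Nilsen \cite{ENW16}. It keeps long-range information only for a small set of vertices that meets every neighborhood. This yields a {\em skeleton} of the path, and a separate local structure fills in the gaps. The oracle thus trades stretch for storage. We use skeletons to trade stretch for work space. Our local structure is a ball that fits in memory. The graph of skeleton edges is never stored, and each of its edges is recomputed when needed. Repeating this on smaller and smaller vertex sets gives the first algorithm.

Each repetition multiplies the running time by a polynomial, so only constantly many are affordable. In polylogarithmic space we need about $\log n/\log\log n$ of them, and each may multiply the time only by a polylogarithmic factor. The difficulty is that the skeleton graphs have large degrees, so even listing the lightest edges of a vertex is expensive.

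We therefore define truncations of these graphs to many different degrees. A truncation of large degree is expensive to query, so we allow it to be used only several stages after it is defined. Its cost is then absorbed by the cost of those stages. This delay is inspired by the concurrent threads in the minimum spanning tree algorithm of Chong, Han and Lam \cite{CHL01}. It remains to show that the path can afford to wait. If one of its edges is lost in a truncation, then an endpoint has many close neighbors, and one of them survives for many stages. Rerouting the path through this neighbor buys the time that we need.

\subsection{Related Work}
Shortest paths can be found in polynomial time and space $O(n^{1/2+\delta})$ in grid graphs \cite{AD11} and planar graphs \cite{CT15}. For directed reachability, the bound of \cite{BBRS98} is tight in a restricted model \cite{EPA99}. See \cite{CDKMR26} for recent progress with catalytic memory.

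Several of our ingredients are standard. Skeletons on sampled vertices go back to Ullman and Yannakakis \cite{UY91}, and Barnes and Ruzzo \cite{BR91} use a recursion on landmarks for connectivity. The passage from one skeleton graph to the next is a variant of the subemulators of Andoni, Stein and Zhong \cite{ASZ20}. Nested samples and inverse balls come from Thorup and Zwick \cite{TZ05}, and truncated distance products appear in \cite{CDKL19}. As in \cite{Nis94}, we fix hash functions one at a time.

\subsection{Organization of the Paper}
Section~\ref{sec:pre} fixes notation, and Section~\ref{sec:hit} constructs the vertex sets. The first algorithm is in Section~\ref{sec:simple}, and the main one is in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:pre}
The input is an undirected graph $G=(V,E)$ with $V=\{1,\dots,n\}$, and two vertices $s\ne t$. Weights are positive integers bounded by a fixed polynomial in $n$. The input is read-only, the output is write-only, and space is the number of bits of work memory. Logarithms are to base 2, and we assume that $n$ exceeds a suitable constant.

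It suffices to report an $s$-$t$ walk with polynomially many edges. A simple path is extracted from it by always jumping to the last occurrence of the current vertex, rerunning the algorithm to read the walk.

\begin{definition}\label{def:ball}
Let $F$ be a graph with positive weights and metric $d_F$, and let $D\ge2$. Order the component of a vertex $x$ by distance from $x$, breaking ties by name. The {\em ball} $B(x)$ consists of the first $D$ vertices in this order, or of the whole component if it is smaller. The ball is {\em full} if $|B(x)|=D$. Its {\em radius} $\rho(x)$ is $\max_{z\in B(x)}d_F(x,z)$ if it is full, and $\infty$ otherwise.
\end{definition}

\begin{lemma}\label{lem:ball}
Let $x,y$ be in the same component of $F$.
\begin{enumerate}
\item Fewer than $D$ vertices are at distance less than $\rho(x)$ from $x$, and all of them are in $B(x)$.
\item $\rho(x)\le\rho(y)+d_F(x,y)$.
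\item If $z\in B(x)$ and $y$ is on a shortest $x$-$z$ path, then $y\in B(x)$ and $z\in B(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first item is immediate. For the second, if $B(y)$ is full then its $D$ vertices are within distance $\rho(y)+d_F(x,y)$ of $x$. For the third, $y$ is no later than $z$ in the order of $x$. Moreover, if $z'$ precedes $z$ in the order of $y$, then $d_F(x,z')\le d_F(x,y)+d_F(y,z')\le d_F(x,z)$. Equality implies $d_F(y,z')=d_F(y,z)$, so $z'$ also precedes $z$ in the order of $x$. \qed
\end{proof}

Dijkstra's algorithm finds $B(x)$, with its distances and shortest paths, while storing only $O(D)$ vertices and numbers. To find the next vertex, it rescans the edges of the vertices already found.

\section{Hitting Sets with Short Descriptions}\label{sec:hit}

Both algorithms use nested sets $V=S_0\supseteq S_1\supseteq\dots\supseteq S_T=\{s,t\}$. We cannot store these sets, so each is described by a few hash functions.

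Fix an integer $b$ with $300\log n\le b\le n$ and a prime $q$ with $n^2<q\le2n^2$. For $a,a'\in\mathbb{Z}_q$ let
\[
A_{a,a'}=\{v\in V\mid (av+a')\bmod q<\lceil16q/b^2\rceil\}~.
\]
For uniformly random $a,a'$, the events $v\in A_{a,a'}$ are pairwise independent and have a common probability $p\in[16/b^2,17/b^2]$. We say that a set $A$ {\em serves} a set $U$ if $|A\cap U|\ge|U|/b^2$.

\begin{algorithm}
\caption{$\texttt{Thin}(S,{\cal U})$}\label{alg:thin}
\begin{algorithmic}[1]
\STATE $S'=\{s,t\}$, $S^-=S\setminus\{s,t\}$.
\WHILE {${\cal U}\ne\emptyset$}
\STATE Find $a,a'$ such that $A=A_{a,a'}$ serves at least half of ${\cal U}$, and $|A\cap S^-|\le4p|S^-|$.
\STATE $S'\leftarrow S'\cup(A\cap S)$.
\STATE Remove from ${\cal U}$ the sets served by $A$.
\ENDWHILE
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:thin}
Let $\{s,t\}\subseteq S\subseteq V$, and let ${\cal U}$ be an indexed family of at most $n^3$ subsets of $S$, each of size at least $b^2$. Algorithm~\ref{alg:thin} finds a set $\{s,t\}\subseteq S'\subseteq S$ that serves every $U\in{\cal U}$ and satisfies $|S'\setminus\{s,t\}|\le|S\setminus\{s,t\}|/b$. Given membership tests for $S$ and for the sets of ${\cal U}$, it takes polynomial time and $O(\log^2n)$ space, and describes $S'$ within $S$ by $O(\log^2n)$ bits.
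\end{lemma}
\begin{proof}
Choose $a,a'$ at random. For $U\in{\cal U}$, the variable $|A\cap U|$ has mean $\mu=p|U|\ge16$ and variance at most $\mu$. By Chebyshev's inequality it is below $\mu/2$ with probability at most $1/4$, and otherwise $A$ serves $U$. By Markov's inequality, the two requirements of line 3 fail with probabilities at most $1/2$ and $1/4$, respectively. So a suitable pair exists, and we find it by trying all $q^2$ pairs.

There are at most $4\log n$ iterations. Hence
\[
|S'\setminus\{s,t\}|\le4\log n\cdot\frac{68}{b^2}\cdot|S^-|\le\frac{|S^-|}{b}~.
\]
We store only the chosen pairs, which determine both $S'$ and the current family ${\cal U}$. \qed
\end{proof}

From now on $T=\lfloor\log_bn\rfloor+1$, so that $n<b^T\le n^2$. Starting from $S_0=V$, $T$ applications of Lemma~\ref{lem:thin} end with $S_T=\{s,t\}$.

\section{Stretch $1+\epsilon$ in Small Polynomial Space}\label{sec:simple}

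This section applies the skeleton idea directly. It gives better stretch than the algorithm of Section~\ref{sec:main}, but its running time is polynomial only for constant $k$.

\begin{theorem}\label{thm:simple}
For any constants $0<\epsilon\le1$ and $k\ge1$, there is a deterministic algorithm that reports an $s$-$t$ path of stretch $1+\epsilon$, if $s$ and $t$ are connected, in time $n^{O(k^2/\epsilon)}$ and space $O(n^{1/k}\log n)$.
\end{theorem}
\begin{proof}
Let $b=\max\{\lceil300\log n\rceil,\lceil n^{1/(2k)}\rceil\}$, so $T\le2k+1$, and let $h=\lceil4T/\epsilon\rceil$. We define a graph $G_c$ on $S_c$ for $0\le c\le T$, with $G_0=G$. Given $G_c$, take its balls with $D=b^2$, and apply Lemma~\ref{lem:thin} to the full ones to obtain $S_{c+1}$. A {\em step} is an edge of $G_c$, or a pair $\{x,y\}$ with $y\in B(x)$, of length $d_{G_c}(x,y)$. Two vertices of $S_{c+1}$ are adjacent in $G_{c+1}$ if a walk of at most $4h$ steps joins them. The weight of the edge is the least length of such a walk.

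We claim that $d_{G_{c+1}}(s,t)\le(1+2/h)\,d_{G_c}(s,t)$. Cut a shortest $s$-$t$ path of $G_c$ into hops. The hop from $x$ ends at the first later vertex at distance at least $\rho(x)$ from $x$. By Lemma~\ref{lem:ball} it can be made in at most two steps. When no such vertex remains, $t$ is reached by at most one final step.

Group the hops into consecutive blocks of $h$, leaving fewer than $h$ at the end. In each block take a shortest hop, starting at $x$, say. The ball $B(x)$ is full, so it contains some $z\in S_{c+1}$, and $d_{G_c}(x,z)\le\rho(x)$ is at most $1/h$ of the length of the block. Insert the detour from $x$ to $z$ and back. The length grows by a factor of at most $1+2/h$. Among $s$, the inserted vertices and $t$, any two consecutive ones are at most $2(2h-1)+2=4h$ steps apart. This proves the claim.

The graph $G_T$ thus has an edge $st$ of weight at most $(1+2/h)^Td_G(s,t)\le(1+\epsilon)d_G(s,t)$. We compute the weight of a pair in $G_{c+1}$ by trying all sequences of at most $4h+1$ vertices, using $n^{O(h)}$ recursive queries to $G_c$. The recursion has depth $T$, and each level stores $O(b^2+h)$ vertices and numbers of $O(\log n)$ bits. The time is $n^{O(hT)}$, and this also covers finding the sets $S_c$ in order. Finally, we expand the edge $st$ recursively into a walk in $G$ of the same length. \qed
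\end{proof}

\section{Polylogarithmic Space}\label{sec:main}

We now remove the dependence of the running time on $k$.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given $G,s,t$ and any integer $k\ge1$, reports an $s$-$t$ path of stretch $2^{O(k)}$, or correctly states that there is no $s$-$t$ path. It runs in time $n^{O(1)}$ and space $O(n^{1/k}\log^2n+\log^6n)$. The hidden constants do not depend on $k$.
\end{theorem}

\paragraph{Proof Overview:} At each stage $c$ we define graphs of shortcuts on $S_c$. A graph of {\em width} $j$ has degree about $b^j$, and a query to it makes $b^{O(j)}$ recursive queries. It may be used only from stage $c+\Omega(j)$ on, which keeps the total time at $b^{O(T)}$. To bound the stretch we follow a skeleton of one shortest path through the stages. Each gap of the skeleton is filled by a walk of shortcuts. We maintain that the widths and remaining delays along this walk are at most proportional to the number of stages that its two ends still have to live.

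\subsection{Construction}\label{sec:construction}

We first make the maximum degree at most 3. Let $N=2|E|\le n^2$. Replace every vertex by a path of unit edges, with one vertex for each incident edge, and multiply the original weights by $N$. A distance $d\ge1$ becomes a distance between $Nd$ and $Nd+N\le2Nd$, so this loses a factor of at most 2 in stretch. The new graph can be read in logarithmic space. From now on $G$ denotes this graph and $n$ its number of vertices. Set
\[
b=\max\{\lceil300\log n\rceil,\lceil n^{1/(8k)}\rceil\}~,\qquad J=8T+4~.
\]
Note that $T\le8k+1$ and $J\le b$.

A {\em shortcut graph} has a {\em width} and a {\em due date}. Its edges are called {\em shortcuts}, and inherit these two numbers. The graph $G$ is a shortcut graph of width 1 and due date 0. For every stage $0\le c\le T$ and every $4\le j\le J$ we define two more, $W_{c,j}$ and $H_{c,j}$, on the vertex set $S_c$. Both have
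\[
\mbox{width } j\qquad\mbox{and due date } c+\lceil j/128\rceil~.
\]
Assume that $S_c$ and the graphs of the earlier stages are defined.

\paragraph{Composing and Truncating:} A {\em $(c,j)$-walk} is a walk of shortcuts, all due by $c$, whose widths sum to at most $16j$. Let $Z_{c,j}$ be the graph in which distinct $u,v\in S_c$ are adjacent if a $(c,j)$-walk joins them. The weight of $uv$ is the least length of such a walk. Order the neighbors of each vertex by weight, and then by name. The graph $W_{c,j}$ consists of the edges $uv$ of $Z_{c,j}$ such that each of $u,v$ is among the first $b^j$ neighbors of the other.

\paragraph{Local Shortcuts:} Let $F_c=W_{c,4}$, with metric $d_c$. Let $B_c(x)$ and $\rho_c(x)$ be the balls and radii of $F_c$ for $D=b^4$. The {\em inverse ball} of $z$ is $C_c(z)=\{x\mid z\in B_c(x)\}$, ordered by distance from $z$, and then by name. The graph $H_{c,j}$ has an edge $xz$ of weight $d_c(x,z)$ whenever $x\ne z$ is among the first $b^j$ vertices of $C_c(z)$. Its degree is at most $b^j+b^4$.

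\paragraph{The Next Set:} A {\em crowd} of stage $c$ is any of the following subsets of $S_c$, where $4\le j\le J$:
\begin{itemize}
\item the first $b^j$ neighbors of a vertex in $Z_{c,j}$, if it has that many;
\item a full ball $B_c(x)$;
\item the first $b^j$ vertices of an inverse ball $C_c(z)$, if it has that many.
\end{itemize}
For $c<T$ we obtain $S_{c+1}$ from Lemma~\ref{lem:thin}. The family consists of the sets $U\cap S_c$ of size at least $b^2$, where $U$ is a crowd of stage at most $c$. There are $O(nT^2)\le n^3$ such sets.

The {\em rank} of $v$ is the largest $c$ with $v\in S_c$. In particular $s$ and $t$ have rank $T$.

\begin{lemma}\label{lem:crowd}
A crowd of stage $c$ and size $b^j$ contains a vertex of rank at least $c+\lfloor j/2\rfloor$.
\end{lemma}
\begin{proof}
Let $U$ be the crowd. Since $b^j\le|S_c|<2+b^{T-c}$, we have $c+j\le T$. By induction on $i$, Lemma~\ref{lem:thin} gives $|U\cap S_{c+i}|\ge b^{j-2i}$ for all $0\le i\le j/2$. \qed
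\end{proof}

The algorithm finds $S_1,\dots,S_T$ in order, and then looks for the edge $st$ in $Z_{T,4}$. Every shortcut stands for a walk in $G$ whose length is the weight of the shortcut. So this edge can exist only if $s$ and $t$ are connected. Each stage multiplies the largest weight by at most $16Jb^4=b^{O(1)}$, so all weights have $O(\log n)$ bits.

Nothing is stored permanently except the descriptions of the sets $S_c$. Each vertex of a shortcut graph of width $j$ has a list of at most $2b^j$ slots, possibly empty or repeated, that contains all its edges. A {\em query} asks for the neighbor and the weight in a given slot.

\begin{lemma}\label{lem:query}
A query to $W_{c,j}$ or $H_{c,j}$ can be answered with $b^{O(j)}$ queries to shortcut graphs due by $c$. The same holds for listing a crowd of stage $c$ and size $b^j$, and for computing the weight of a pair in $Z_{c,j}$. The additional space is $O(b^4\log n)$, and the time between consecutive queries is polynomial in $n$.
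\end{lemma}
\begin{proof}
There are at most $2(T+1)\le b$ shortcut graphs of each width. So a shortcut of width $i$ leaving a given vertex is specified by one of at most $2b^{i+1}\le b^{3i}$ choices of a graph and a slot. The $(c,j)$-walks from $u$ are therefore specified by at most $(2b^3)^{16j}\le b^{64j}$ descriptions, each of $O(j\log b)=O(\log n)$ bits.

One pass over these descriptions finds the weight of a given pair in $Z_{c,j}$. One pass also finds the neighbor of $u$ that follows a given one in the order. Indeed, we look for the smallest pair (length, endpoint) after the given one, and use a nested pass to check that this length is the least for this endpoint. Repeating this $b^j$ times lists the first $b^j$ neighbors of $u$. Slot $i$ of $u$ in $W_{c,j}$ holds the $i$-th neighbor $v$ if $u$ is among the first $b^j$ neighbors of $v$, and is empty otherwise.

A ball $B_c(x)$ is computed with $b^{O(1)}$ queries to $F_c$. For $x\in C_c(z)\setminus\{z\}$, define the {\em parent} of $x$ as its neighbor of smallest name on a shortest $x$-$z$ path in $F_c$. By Lemma~\ref{lem:ball}, the parent is in $C_c(z)$, and it is determined by the balls of $x$ and of its neighbors. It is closer to $z$ than $x$ is. Hence the first $i$ vertices of $C_c(z)$ form a tree rooted at $z$, and the next vertex is a child of one of them.

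Given the $i$-th vertex, we can test membership in this tree. The children of a vertex are among its at most $b^4$ neighbors. So we can traverse the tree while remembering $O(1)$ vertices, and find the next vertex of $C_c(z)$ with $i\cdot b^{O(1)}$ queries. This lists the first $b^j$ vertices of $C_c(z)$ with $b^{O(j)}$ queries. The list of $u$ in $H_{c,j}$ consists of the first $b^j$ vertices of $C_c(u)$, followed by those $z\in B_c(u)$ for which $u$ is among the first $b^j$ vertices of $C_c(z)$, with $u$ itself left out. \qed
\end{proof}

\paragraph{Bounding the Space:} A graph due by $c$ is either $G$ or belongs to a stage smaller than $c$. So the recursion in Lemma~\ref{lem:query} has depth at most $T+1=O(\log n)$, and takes $O(b^4\log^2n)$ space. The descriptions of the sets take $O(\log^3n)$ bits. The degree reduction at most squared the number of vertices, so in terms of the original $n$ we have $b^4=O(n^{1/k}+\log^4n)$. This gives the space bound of Theorem~\ref{thm:main}.

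\paragraph{Running Time:} Let $\tau_0=n^{O(1)}$ bound the time of a query to $G$, and the time between consecutive queries in Lemma~\ref{lem:query}. We claim that, for an absolute constant $\beta$, a query to a graph due by $e$ takes time at most $b^{128\beta e}\tau_0$. Consider a graph of stage $c$ and width $j$ that is due by $e$. Then $c<e$ and $j\le128(e-c)$. By Lemma~\ref{lem:query} and induction on $e$, for a large enough $\beta$ the query takes time at most
\[
b^{\beta j}\cdot b^{128\beta c}\tau_0\le b^{128\beta e}\tau_0~.
\]
All stages and widths are $O(T)$, and $b^T\le n^2$. So every operation in Lemma~\ref{lem:query} takes polynomial time. The $T$ runs of Algorithm~\ref{alg:thin} perform polynomially many such operations, each involving only sets that were already found.

\subsection{Bounding the Stretch}\label{sec:stretch}

Assume that $s$ and $t$ are connected. We show that $Z_{T,4}$ has an edge $st$ of weight at most $9^Td_G(s,t)$. The objects in this subsection serve only the analysis.

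The {\em excess} of $v\in S_c$ is $\ex_c(v)=\rank(v)-c$. The {\em load} at stage $c$ of a shortcut of width $j$ and due date $e$ is
\[
j+128\cdot\max\{0,e-c\}~.
\]
The load $\load_c$ of a walk is the sum of the loads of its shortcuts. Since $128(\lceil j/128\rceil-1)<j$,
\begin{equation}\label{eq:fresh}
\mbox{a shortcut of $W_{c,j}$ or $H_{c,j}$ has load at most $2j$ at stage $c+1$.}
\end{equation}

\begin{definition}\label{def:skeleton}
A {\em skeleton at stage $c$} is a sequence of vertices of $S_c$ from $s$ to $t$, together with a walk of shortcuts, called a {\em link}, between every two consecutive vertices. We require that every link $L$, with ends $u,v$, satisfies
\begin{equation}\label{eq:inv}
\load_c(L)\le64\,(\ex_c(u)+\ex_c(v)+1)~.
\end{equation}
The {\em potential} of the skeleton is the sum over its links of ${\rm length}(L)\cdot3^{-\rank(u)-\rank(v)}$.
\end{definition}
A link whose two ends coincide can be deleted, so we assume that there are none. An {\em arm} at a vertex $z\in S_{c+1}$ is a walk of shortcuts that has $z$ as one end, and has load at most $64\,\ex_{c+1}(z)+16$ at stage $c+1$. The next lemma provides the walks that fill in the gaps.

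\begin{lemma}\label{lem:local}
Let $c<T$ and $x\in S_c$.
\begin{enumerate}
\item If $y\ne x$ and $d_c(x,y)<\rho_c(x)/2$, then $xy$ is an edge of $H_{c,4}$.
\item If $\rho_c(x)<\infty$, then for some $z\in S_{c+1}$ there is an arm at $z$ whose other end is $x$, of length at most $2\rho_c(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first item, Lemma~\ref{lem:ball} gives $y\in B_c(x)$ and $d_c(x,y)<\rho_c(y)$. So $x\in C_c(y)$, and fewer than $b^4$ vertices are at least as close to $y$ as $x$ is.

For the second item, $B_c(x)$ is a crowd, so it contains some $z_0\in S_{c+1}$. Let $j\ge4$ be least such that $x$ is among the first $b^j$ vertices of $C_c(z_0)$. We have $j\le J$ because $n<b^T$. In what follows, a shortcut whose ends coincide is omitted.

If $j=4$, take $z=z_0$ and the shortcut $xz_0$ of $H_{c,4}$. It has length at most $\rho_c(x)$, and load at most 8 by \eqref{eq:fresh}.

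If $j>4$, then the first $b^{j-1}$ vertices of $C_c(z_0)$ form a crowd, and all of them precede $x$. By Lemma~\ref{lem:crowd}, one of them, $z$, has $\ex_c(z)\ge\lfloor(j-1)/2\rfloor\ge2$. Thus $z\in S_{c+1}$ and $j\le2\,\ex_{c+1}(z)+4$. Take the shortcuts $xz_0$ and $z_0z$ of $H_{c,j}$. Each has length at most $\rho_c(x)$, and their total load is at most $4j\le8\,\ex_{c+1}(z)+16$. \qed
\end{proof}

\begin{lemma}\label{lem:advance}
For $c<T$, if there is a skeleton at stage $c$, then there is a skeleton at stage $c+1$ whose potential is no larger.
\end{lemma}
\begin{proof}
For a link with ends $u,v$ write $m=\ex_c(u)+\ex_c(v)$. Call a link {\em ready} if all its shortcuts are due by $c$. We proceed in two rounds.

\paragraph{Compressing the Ready Links:} Let $L$ be a ready link with ends $u,v$ and length $\ell$, and let $j=4(m+1)\le J$. By \eqref{eq:inv}, its widths sum to at most $64(m+1)=16j$. So $L$ is a $(c,j)$-walk, and $uv$ is an edge of $Z_{c,j}$ of weight at most $\ell$.

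If $uv$ is an edge of $W_{c,j}$, replace $L$ by this single shortcut. We call the new link {\em compressed}, and do not touch it again in this round. The potential does not grow.

Otherwise one of the ends, say $u$, has $b^j$ neighbors in $Z_{c,j}$ that precede $v$. By Lemma~\ref{lem:crowd}, one of them, $z$, has $\ex_c(z)\ge2(m+1)$. Let $L'$ be a $(c,j)$-walk from $u$ to $z$ of length at most $\ell$. Insert $z$ into the skeleton between $u$ and $v$. The link from $u$ to $z$ is $L'$, and the link from $z$ to $v$ is the reverse of $L'$ followed by $L$.

Both new links are ready, and have load at most $32j=128(m+1)\le64\,\ex_c(z)$. So they satisfy \eqref{eq:inv}. Their total length is at most $3\ell$. Since $z$ has higher rank than both $u$ and $v$, each of them has a larger sum of end ranks than $L$. So again the potential does not grow.

Repeat this while a ready link remains. The process ends, because every split increases the sum of end ranks, which is at most $2T$. Afterwards the following two statements hold.
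\begin{enumerate}
\item[(a)] Every link with $m=0$ is an edge of $F_c$.
\item[(b)] Every link with $m\ge1$ has load at most $\max\{64(m-1),16\}$ at stage $c+1$.
\end{enumerate}
Indeed, a link that was not compressed is not ready, and satisfies \eqref{eq:inv}. It contains a shortcut due after $c$, so its load exceeds 128, which rules out $m=0$. Its load also drops by at least 128 at the next stage, to at most $64(m-1)$. A compressed link with $m=0$ is an edge of $W_{c,4}=F_c$. A compressed link with $m\ge1$ has load at most $8(m+1)$ at stage $c+1$, by \eqref{eq:fresh}. This is 16 for $m=1$, and at most $64(m-1)$ for $m\ge2$.

\paragraph{Removing the Vertices of Rank $c$:} A link with both ends in $S_{c+1}$ has $m\ge2$. By (b) it satisfies \eqref{eq:inv} at stage $c+1$, and we keep it. A link with exactly one end $u$ in $S_{c+1}$ has $m-1=\ex_{c+1}(u)$, so by (b) it is an arm at $u$.

Consider a maximal run $y_0,\dots,y_r$ of consecutive skeleton vertices of rank $c$, where $r\ge0$. It does not contain $s$ or $t$, so it is preceded by an arm and followed by an arm. By (a), its inner links form a walk $\pi$ in $F_c$. Let $\ell$ be the length of $\pi$.

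We choose positions $x_0,\dots,x_h$ on $\pi$, starting with $x_0=y_0$. Given $x_i$, let $x_{i+1}$ be the first later position whose distance from $x_i$ along $\pi$ is at least $\rho_c(x_i)/2$. If there is none, set $h=i$. By the first item of Lemma~\ref{lem:local}, we can go from $x_i$ to $x_{i+1}$ by at most one shortcut of $H_{c,4}$ followed by one edge of $F_c$. Likewise, we can go from $x_h$ to $y_r$ by at most one shortcut of $H_{c,4}$. These walks are no longer than the parts of $\pi$ that they replace.

For each $i<h$ the radius $\rho_c(x_i)$ is finite. The second item of Lemma~\ref{lem:local} gives an arm between $x_i$ and a vertex $z_i\in S_{c+1}$. On reaching $x_i$, we follow this arm to $z_i$ and back. The resulting walk from $y_0$ to $y_r$ has length at most
\[
\ell+\sum_{i<h}4\rho_c(x_i)\le9\ell~.
\]
In the skeleton, replace $y_0,\dots,y_r$ by $z_0,\dots,z_{h-1}$. The new links are obtained by joining this walk to the two flanking arms, and cutting the result at the vertices $z_i$.

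Every new link, with ends $u,v$, consists of an arm at $u$, at most three shortcuts of stage $c$ and width 4, and an arm at $v$. By \eqref{eq:fresh}, its load at stage $c+1$ is at most
\[
\big(64\,\ex_{c+1}(u)+16\big)+24+\big(64\,\ex_{c+1}(v)+16\big)~,
\]
so \eqref{eq:inv} holds at stage $c+1$.

It remains to check the potential. The inner links of the run contributed $\ell\cdot3^{-2c}$. They were replaced by a total length of at most $9\ell$, lying in links whose end ranks sum to at least $2c+2$. Each flanking arm belongs to just one run, and became part of a link with a larger sum of end ranks. So the potential does not grow. Treating all the runs in this way completes the proof. \qed
\end{proof}

A shortest $s$-$t$ path in $G$, with each edge as a link of load 1, is a skeleton at stage 0 of potential at most $d_G(s,t)$. Lemma~\ref{lem:advance} yields a skeleton at stage $T$ with the same bound. Its vertices lie in $\{s,t\}$, so it has a link between $s$ and $t$, and this link has length at most $3^{2T}d_G(s,t)$. By \eqref{eq:inv} its load is at most 64. Hence all its shortcuts are due by $T$, and their widths sum to at most 64. It is thus a $(T,4)$-walk, and $Z_{T,4}$ has an edge $st$ of weight at most $9^Td_G(s,t)$. Including the degree reduction, the stretch is at most $2\cdot9^{8k+1}$.

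\subsection{Reporting the Path}

We expand the edge $st$ of $Z_{T,4}$ recursively. An edge of $Z_{c,j}$ or $W_{c,j}$ is replaced by a $(c,j)$-walk of the same length, found as in Lemma~\ref{lem:query}. An edge $xz$ of $H_{c,j}$ with $z\in B_c(x)$ is replaced by a shortest path of $F_c$, which lies inside $B_c(x)$.

The expansion has depth $O(T)$, and each level stores $O(b^4\log n)$ bits. Its leaves are edges of $G$, whose number is at most the weight of $st$, and hence polynomial. So the walk is produced within the same time and space bounds. Dropping the unit edges added by the degree reduction gives a walk in the original graph. This completes the proof of Theorem~\ref{thm:main}.

\paragraph{Remark:} As a special case, the algorithm decides undirected connectivity in polynomial time and polylogarithmic space, without random walks or expanders. Running it on all pairs approximates the diameter and the radius within the same factor.

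\section{Conclusions}
Approximately shortest paths in undirected graphs can be reported in polynomial time with far less space than is known for exact ones. Space $O(n^\delta)$ suffices for stretch $1+\epsilon$, and polylogarithmic space suffices for stretch $n^{o(1)}$.

Our main algorithm loses a constant factor in each of about $\log n/\log\log n$ stages. We leave open whether constant, or even polylogarithmic, stretch is possible in polynomial time and polylogarithmic space. We also do not know whether stretch $n^{o(1)}$ is possible in space $O(\log n)$.

\begin{thebibliography}{CDKMR26}

\bibitem[AD11]{AD11}
T.~Asano and B.~Doerr. Memory-constrained algorithms for shortest path problem. In {\em CCCG}, 2011.

\bibitem[ASZ20]{ASZ20}
A.~Andoni, C.~Stein, and P.~Zhong. Parallel approximate undirected shortest paths via low hop emulators. In {\em STOC}, 2020.

\bibitem[BBRS98]{BBRS98}
G.~Barnes, J.~F. Buss, W.~L. Ruzzo, and B.~Schieber. A sublinear space, polynomial time algorithm for directed $s$-$t$ connectivity. {\em SIAM J. Comput.}, 27(5), 1998.

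\bibitem[BR91]{BR91}
G.~Barnes and W.~L. Ruzzo. Deterministic algorithms for undirected $s$-$t$ connectivity using polynomial time and sublinear space. In {\em STOC}, 1991.

\bibitem[CDKL19]{CDKL19}
K.~Censor-Hillel, M.~Dory, J.~H. Korhonen, and D.~Leitersdorf. Fast approximate shortest paths in the congested clique. In {\em PODC}, 2019.

\bibitem[CDKMR26]{CDKMR26}
P.~Chmel, A.~Dudeja, M.~Kouck\'y, I.~Mertz, and N.~Rajgopal. Frontier space-time algorithms using only full memory. arXiv:2602.21089, 2026.

\bibitem[CDS26]{CDS26}
S.~Chakraborty, S.~Datta, and K.~Shandilya. Catalytic space-efficient algorithms for distance and determinant. arXiv:2610.41723, 2026.

\bibitem[CHL01]{CHL01}
K.~W. Chong, Y.~Han, and T.~W. Lam. Concurrent threads and optimal parallel minimum spanning trees algorithm. {\em J. ACM}, 48(2), 2001.

\bibitem[CT15]{CT15}
D.~Chakraborty and R.~Tewari. Simultaneous time-space upper bounds for certain problems in planar graphs. arXiv:1502.02135, 2015.

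\bibitem[ENW16]{ENW16}
M.~Elkin, O.~Neiman, and C.~Wulff-Nilsen. Space-efficient path-reporting approximate distance oracles. {\em Theor. Comput. Sci.}, 651:1--10, 2016. arXiv:1410.0768.

\bibitem[EPA99]{EPA99}
J.~Edmonds, C.~K. Poon, and D.~Achlioptas. Tight lower bounds for $st$-connectivity on the NNJAG model. {\em SIAM J. Comput.}, 28(6), 1999.

\bibitem[Nis94]{Nis94}
N.~Nisan. RL $\subseteq$ SC. {\em Comput. Complexity}, 4, 1994.

\bibitem[Rei08]{Rei08}
O.~Reingold. Undirected connectivity in log-space. {\em J. ACM}, 55(4), 2008.

\bibitem[Sav70]{Sav70}
W.~J. Savitch. Relationships between nondeterministic and deterministic tape complexities. {\em J. Comput. Syst. Sci.}, 4(2), 1970.

\bibitem[Tan07]{Tan07}
T.~Tantau. Logspace optimization problems and their approximability properties. {\em Theory Comput. Syst.}, 41(2), 2007.

\bibitem[TZ05]{TZ05}
M.~Thorup and U.~Zwick. Approximate distance oracles. {\em J. ACM}, 52(1), 2005.

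\bibitem[UY91]{UY91}
J.~D. Ullman and M.~Yannakakis. High-probability parallel transitive-closure algorithms. {\em SIAM J. Comput.}, 20(1), 1991.

\end{thebibliography}

\end{document}
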